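\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The singularity probability of random tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
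We find the exact asymptotics of the probability that random sign tensors of a fixed degree $d\ge2$ are linearly dependent, for any number of tensors up to and including the dimension. Dependence is almost always caused by two tensors that agree up to sign. In particular, $n^d$ independent copies of $\xi_1\otimes\cdots\otimes\xi_d$, with factors uniform in $\{-1,1\}^n$, fail to form a basis with probability $(2^{d-1}+o(1))n^{2d}2^{-dn}$. The result for symmetric tensors $\xi^{\otimes d}$ proves a conjecture of Luh in a stronger form. As an application, we determine the number of polynomial threshold functions of degree $d$ up to a factor $1+o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest questions about discrete random matrices asks how likely it is that $n$ random sign vectors in $\R^n$ are linearly dependent. Koml\'os \cite{Komlos} proved that the probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} that it is exponentially small. After improvements in \cite{TV,BVW}, the correct exponent was found by Tikhomirov \cite{Tikhomirov}.

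\begin{theorem}[Singularity of random matrices]\label{thm: matrices}
The probability that $n$ independent uniform vectors in $\{-1,1\}^n$ are linearly dependent is $2^{-n+o(n)}$.
\end{theorem}

Behind this result stands a general expectation: a discrete random matrix should be singular essentially only for a trivial reason, such as a repeated column. For precise results of this kind on matrices with independent entries, see \cite{JSS,HSW}.

The same question arises for tensors, in connection with tensor decompositions \cite{BCMV,Anari}, Reed--Muller codes \cite{ASW} and threshold functions \cite{BV}. A simple tensor of degree $d$ has $n^d$ coordinates but is built from only $dn$ random variables, so its coordinates are far from independent. Vershynin \cite{Vershynin} developed concentration inequalities for such tensors, and deduced that $(1-o(1))n^d$ of them are linearly independent, and even well conditioned, with high probability.

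\subsection{New results}

Here we go all the way to the dimension and find the probability of failure, including its leading constant. Let $\xi,\xi_1,\ldots,\xi_d$ be independent and uniform in $\{-1,1\}^n$. We consider two models of a {\em random sign tensor} $X$:
\begin{equation}\label{eq: models}
\begin{aligned}
&\text{simple:} & X&=\xi_1\otimes\cdots\otimes\xi_d, & N&=n^d, & Q&=2^{d(n-1)};\\
&\text{symmetric:} & X&=\xi^{\otimes d}, & N&=\textstyle\sum_{i=0}^d\binom{n-1}{i}, & Q&=2^{n-1}.
\end{aligned}
\end{equation}
In each model, $N$ is the dimension of the span of all values of $X$, and $Q$ is the number of these values up to sign. Among $m\le N$ independent copies of $X$, some two agree up to sign with probability about $\binom m2/Q$. Our main result says that all other dependencies together are negligible in comparison.

\begin{theorem}[Singularity of random tensors]\label{thm: main}
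Fix $d\ge2$, and let $X_1,X_2,\ldots$ be independent copies of $X$ in either model \eqref{eq: models}. Then, for every $2\le m\le N$,
$$
\P\{X_1,\ldots,X_m\text{ are linearly dependent}\}
=\Big(1+O\Big(\frac1N\Big)\Big)\binom m2\frac1Q .
$$
The implicit constant depends only on $d$.
\end{theorem}

The case $m=N$ is the analogue of a square matrix.

\begin{corollary}[At the dimension threshold]\label{cor: square}
Fix $d\ge2$. The probability that $X_1,\ldots,X_N$ are linearly dependent is
$$
(2^{d-1}+o(1))\,n^{2d}\,2^{-dn}\quad\text{in the simple model},
$$
and it is $(1+o(1))N^22^{-n}$ in the symmetric model.
\end{corollary}

\subsection{Related results}

The closest work is that of Luh \cite{Luh}. He proved that in the symmetric model with $d$ fixed and $m=N$, the probability of dependence tends to zero, with a bound that does not go below $n^{-1/2}$. He conjectured that the true value is $2^{-n+o(n)}$, as in Theorem~\ref{thm: matrices}. Corollary~\ref{cor: square} confirms this and identifies the factor $2^{o(n)}$.

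Below the dimension threshold, linear independence of symmetric tensors was established by Abbe, Shpilka and Wigderson \cite{ASW}, and quantitative versions for simple tensors are in \cite{BCMV,Anari,Vershynin}. Baldi and Vershynin \cite{BV}, extending the work of Odlyzko \cite{Odlyzko}, studied whether the span of $(1-o(1))N$ random tensors contains any further sign tensor. Several of these papers allow $d$ to grow or bound the smallest singular value. We do neither.

\subsection{Application: counting polynomial threshold functions}

Let $T(n,d)$ be the number of functions $\{0,1\}^n\to\{-1,1\}$ that can be written as the sign of a real polynomial of degree at most $d$. With $N=\sum_{i\le d}\binom ni$, the classical bound on the number of regions of a hyperplane arrangement \cite{Cover} gives
\begin{equation}\label{eq: Cover}
T(n,d)\le2\sum_{i=0}^{N-1}\binom{2^n-1}{i}.
\end{equation}
Zuev \cite{Zuev} showed for $d=1$, and Baldi and Vershynin \cite{BV} for every fixed $d$, that the {\em logarithms} of the two sides are asymptotically equal. Anthony \cite{Anthony} recently proved this uniformly over all degrees. For fixed degree, we show that the two sides themselves are asymptotically equal.

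\begin{theorem}[The number of polynomial threshold functions]\label{thm: PTF}
Fix $d\ge2$ and let $N=\sum_{i\le d}\binom ni$. Then
$$
T(n,d)=(2+o(1))\binom{2^n}{N-1}.
$$
\end{theorem}

The corresponding formula for $d=1$ is asserted in a preprint of Irmatov \cite{Irmatov}, who also relates it to the singularity problem.

\subsection{Our approach}

A normal vector to $N-1$ random tensors can be viewed as an integer polynomial $f$ on a discrete cube with $Q$ points. We would like to know that $f$ has only $O(N)$ zeros. To see this we reduce $f$ modulo $2,4,8,\ldots$ and show that the number of zeros is halved, up to a small error, at each step.

Consider the first modulus $2^j$ at which halving fails. The number of zeros is then at most about twice what it should be. So in a union bound over all polynomials modulo $2^j$, we overpay by a factor of about $2$ for each tensor, or $2^N$ in total. It is therefore enough to show that halving fails for at most a $2^{-2N}$ fraction of {\em all} polynomials. Stopping at the first bad scale, and then making the normal vector random, are ideas of Tikhomirov \cite{Tikhomirov}, who works with real approximations. Modular reduction has also been used before in singularity problems, see e.g.\ \cite{FJLS,NW}.

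The last binary digits of the coefficients carry only $N$ random bits, so they cannot produce the bound $2^{-2N}$. We use the last twenty digits. This reduces the problem to showing that the zeros of $f$ modulo $2^{j-20}$ satisfy few short linear relations modulo $2^{20}$, which can be done by counting. The argument continues to work until only $O(N)$ zeros are left. One complication is that $f$ may vanish on a large set of small rank, such as a subcube. At each step we set aside one such set.

The assumption $d\ge2$ helps us here. It makes $N$ much larger than $\log Q$, so events of probability $2^{-cN}$ can be ignored.

\subsection{Open problems}

It is natural to expect that Theorem~\ref{thm: main} persists for growing degrees. We also expect that {\em distinct} tensors are dependent with probability exponentially smaller than $1/Q$, whereas our bound is $O(N/Q)$. Finally, it would be interesting to bound the lower tail of the smallest singular value with an additive error as small as the probability in Corollary~\ref{cor: square}.

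\subsection{The rest of the paper}

Section~\ref{s: prelims} translates the problem into the language of polynomials and proves the anti-concentration estimates we need. Section~\ref{s: short} deals with short relations. The halving step is proved for a uniformly random polynomial in Section~\ref{s: zeros}. It is transferred to the normal vector in Section~\ref{s: proof}, where Theorem~\ref{thm: main} follows. Theorem~\ref{thm: PTF} is proved in Section~\ref{s: applications}.

\section{Preliminaries}\label{s: prelims}

The degree $d\ge2$ is fixed, and $C,c,c_0,\ldots$ are positive constants that depend only on $d$. We always assume that $n$ is large in terms of $d$ and any other fixed parameters. In both models $N\asymp n^d$ and $2^{n-1}\le Q\le2^{dn-1}$. In particular,
$$
N=2^{o(n)}\quad\text{and}\quad Q=2^{o(N)},
$$
which we use without comment. We write $\ex(t)=\exp(2\pi\sqrt{-1}\,t)$.

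\subsection{From tensors to monomials}

In the simple model, let $V$ be a union of $d$ disjoint blocks of size $n-1$, and let $\Delta$ consist of the subsets of $V$ with at most one element in each block. In the symmetric model, let $|V|=n-1$, and let $\Delta$ consist of the subsets of size at most $d$. Put
$$
\Omega=\{0,1\}^V,\qquad x^S=\prod_{t\in S}x(t),\qquad v(x)=(x^S)_{S\in\Delta}.
$$
Then $|\Omega|=Q$ and $|\Delta|=N$.

Multiply each factor of $X$ by its last coordinate, which changes $X$ at most by a sign, and write the other coordinates of the factors as $1-2x(t)$. This produces a uniform point $x\in\Omega$. The coordinates of the normalized tensor span the same space of real functions of $x$ as the monomials $x^S$, $S\in\Delta$. Hence $X_1,\ldots,X_m$ are linearly dependent if and only if the corresponding vectors $v(x_1),\ldots,v(x_m)$ are. In that case we call the points $x_1,\ldots,x_m$ {\em $\R$-dependent}. Two tensors agree up to sign exactly when their points coincide. From now on, {\em random points} are independent and uniform in $\Omega$.

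A {\em polynomial} is a coefficient vector $f$ indexed by $\Delta$, with values $f(x)=\langle f,v(x)\rangle$. An integer polynomial is {\em primitive} if its coefficients have no common divisor. Over $\R$ or $\F_2$, a nonzero polynomial satisfies
\begin{equation}\label{eq: min distance}
\P\{f(x)\ne0\}\ge2^{-d}.
\end{equation}
Indeed, it stays nonzero however we fix the variables outside a monomial of maximal degree.

\subsection{Linear algebra modulo 2}

We call points $x_1,\ldots,x_r$ {\em $2$-independent} if the vectors $v(x_i)$ are linearly independent over $\F_2$. A {\em $2$-circuit} is a minimal $2$-dependent set; its vectors sum to zero modulo $2$. The {\em rank} of a set of points is the rank of their vectors over $\F_2$. The {\em flat} spanned by a set of points consists of all $x$ such that $v(x)$ lies in the $\F_2$-span of their vectors. The empty set is a flat, and there are at most $Q^{r+1}$ flats of rank at most $r$.

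If $x_1,\ldots,x_r$ are $2$-independent, their vectors have an odd $r\times r$ minor. So for $f$ uniform modulo $2^j$,
\begin{equation}\label{eq: uniform values}
\P_f\{f(x_1)\equiv\cdots\equiv f(x_r)\equiv0 \bmod 2^j\}=2^{-jr}.
\end{equation}

The next lemma is a form of the standard footprint bound; compare \cite{ASW,BHL}.

\begin{lemma}[Hitting a subspace]\label{lem: subspace}
Let $\Delta'$ be a family of subsets of size at most $d$ of a finite set $V'$, with each element of $V'$ lying in at most $D$ of them. Let $W\subset\F_2^{\Delta'}$ be a subspace of codimension $s$. Then, for $x$ uniform in $\{0,1\}^{V'}$,
$$
\P\{(x^S)_{S\in\Delta'}\in W\}\le(1-2^{-d})^{s/(dD)}.
$$
\end{lemma}

\begin{proof}
Let $B$ be the set of $x$ in question, which we may assume nonempty. Order all subsets of $V'$ by size and then lexicographically. Call $S$ {\em standard} if $x^S$, as a function from $B$ to $\F_2$, is not a linear combination of earlier monomials. There are exactly $|B|$ standard sets, and the empty set is one of them. Multiplying a relation by a new variable shows that supersets of nonstandard sets are nonstandard.

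The monomials from $\Delta'$ span a space of dimension at most $|\Delta'|-s$ on $B$. Thus at least $s$ members of $\Delta'$ are nonstandard, and we can greedily select at least $s/(dD)$ disjoint ones. A standard set contains none of these, which gives the bound on $|B|$.
\end{proof}

\subsection{Biased polynomials}

For the modulus $2$, estimates like the following one go back to \cite{BHL,KLP}. It is essential for us that the count stays small for higher powers of $2$.

\begin{lemma}[Few polynomials are biased]\label{lem: bias}
Fix $q=2^b$ with $b\ge1$, and $\e\in(0,1)$. There is $\gamma=\gamma(d,b,\e)>0$ such that at most $2^{\e N}$ polynomials $f$ modulo $q$ satisfy
$$
|\E_x\ex(f(x)/q)|>2^{-\gamma n}.
$$
\end{lemma}

\begin{proof}
{\em Step 1. Multilinear forms.}
Let $z_1,\ldots,z_d$ be independent, each the difference of two independent uniform vectors in $\{0,1\}^s$. We claim that for some $\alpha>0$ and all large $s$, at most $2^{\e s^d}$ of the $d$-linear forms $T$ on $(\Z/q\Z)^s$ satisfy
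\begin{equation}\label{eq: biased form}
\E\ex\big(T(z_1,\ldots,z_d)/q\big)\ge2^{-\alpha s}.
\end{equation}

Put $z=z_1\otimes\cdots\otimes z_{d-1}$ and view $T$ as an $s\times s^{d-1}$ matrix. Averaging over $z_d$ turns the left side of \eqref{eq: biased form} into $\E\prod_i\cos^2(\pi(Tz)_i/q)$. Call a vector in $(\Z/q\Z)^s$ {\em sparse} if it has at most $\theta s$ nonzero entries, where $\theta>0$ is so small that there are at most $2^{\e s/4}$ sparse vectors. If $Tz$ is not sparse, the product is at most $\cos^{2\theta s}(\pi/q)$. So for small $\alpha$, \eqref{eq: biased form} implies that $Tz$ is sparse with probability at least $2^{-\alpha s-1}$.

Draw $k=\lceil(1-\e/(4b))s^{d-1}\rceil$ independent copies of $z$. The vectors $z_i$ are uniform modulo $2$, so Lemma~\ref{lem: subspace} applies with $D=s^{d-2}$. If $\alpha$ is small, it shows that each copy lies in the $\F_2$-span of the previous ones with conditional probability at most $2^{-\alpha s-2}$. Thus, for each $T$ satisfying \eqref{eq: biased form}, with probability at least $2^{-(\alpha s+2)k}$ the copies are linearly independent modulo $2$ and all their images are sparse.

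On the other hand, for any $k$ vectors that are independent modulo $2$, all $k$-tuples of images arise from equally many $T$. So the number of $T$ with sparse images is at most $q^{s^d-sk}2^{\e sk/4}\le2^{\e s^d/2}$. By double counting, at most $2^{\e s^d/2+(\alpha s+2)k}$ forms satisfy \eqref{eq: biased form}. Taking $\alpha\le\e/4$ proves the claim.

\medskip
{\em Step 2. General polynomials.}
In the simple model, $V$ is already divided into blocks of size $s=n-1$. In the symmetric model, choose $t$ disjoint blocks of size $s=\lfloor(n-1)/t\rfloor$, with $t$ a large constant depending on $d,b,\e$. In both cases, all but $\e N/b$ monomials consist of $d$ variables from $d$ different blocks.

Let $f$ be as in the lemma. Choose any $d$ blocks, and let $T$ be the form given by the coefficients of the monomials with one variable in each. Fix the variables outside these blocks so that $|\E\ex(f/q)|$ does not decrease. Now apply the Cauchy--Schwarz inequality once for each block. This replaces $f$ by its $d$-fold difference, in which all monomials that miss a block cancel. We get
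$$
2^{-2^d\gamma n}\le\E\ex\big(T(z_1,\ldots,z_d)/q\big).
$$
For small $\gamma$, Step~1 applies to each such $T$. Different choices of blocks involve disjoint sets of coefficients, so there are at most $2^{\e N}q^{\e N/b}=2^{2\e N}$ possibilities for $f$. It remains to replace $\e$ by $\e/2$.
\end{proof}

\begin{corollary}[Anti-concentration]\label{cor: anti}
Let $x_1,\ldots,x_\ell$ be random points.
\begin{enumerate}[(i)]
\item There is $\gamma=\gamma(d)\in(0,1)$ such that every affine subspace $W\subset\F_2^N$ of dimension at most $N/4$ satisfies
$$
\P\{v(x_1)+\cdots+v(x_\ell)\in W\}\le2^{-\gamma n\ell}+2^{-N/2}.
$$
\item Fix $q=2^b$. If at least $N/\sqrt n$ of the integers $u_1,\ldots,u_\ell$ are odd, then
$$
\P\{u_1v(x_1)+\cdots+u_\ell v(x_\ell)\equiv0\bmod q\}\le(2/q)^N.
$$
\end{enumerate}
\end{corollary}

\begin{proof}
By Fourier inversion, the probability in (i) is at most the average of $|\E_x\ex(f(x)/2)|^\ell$ over a space of at least $2^{3N/4}$ polynomials. Apply Lemma~\ref{lem: bias} with $\e=1/4$.

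The probability in (ii) equals $q^{-N}\sum_f\prod_i\E_x\ex(u_if(x)/q)$. By Lemma~\ref{lem: bias} with $\e=1/2$, for all but $q2^{N/2}$ polynomials $f$ each factor with odd $u_i$ has modulus at most $2^{-\gamma'n}$, where $\gamma'=\gamma'(d,b)>0$. So the probability is at most $q^{1-N}2^{N/2}+2^{-\gamma'N\sqrt n}\le(2/q)^N$.
\end{proof}

\section{Short relations}\label{s: short}

\begin{definition}[Tangled sequences]
A $2$-independent sequence $x_1,\ldots,x_r$ is {\em tangled} if every index belongs to a set $I\subset\{1,\ldots,r\}$ with $|I|\ge2$ such that
\begin{equation}\label{eq: tangled}
\sum_{a\in I}v(x_a)\equiv v(y)\bmod2\quad\text{for some }y\in\Omega.
\end{equation}
\end{definition}

For example, any basis of a union of $2$-circuits is tangled. Indeed, no point can lower the rank of such a union by its removal, so each basis point occurs in the expansion of some other point of the union.

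\begin{lemma}[Tangled sequences are rare]\label{lem: tangled}
There are constants $0<c_0\le1/(2d)$ and $\kappa>0$ such that the following holds for $r_0=\lfloor c_0N/n\rfloor$. If $1\le r\le2r_0$, then $r$ random points form a tangled sequence with probability at most $2^{-\kappa nr}$.
\end{lemma}

\begin{proof}
Cover $\{1,\ldots,r\}$ by sets $I_1,I_2,\ldots$ satisfying \eqref{eq: tangled}, each containing a new index, and let $B_h=I_h\setminus\bigcup_{g<h}I_g$. There are at most $r^r=2^{o(nr)}$ possible ordered partitions $(B_h)$. Fix one and expose its groups of points in order. It is enough to find, for each group of size $\ell$, a necessary condition on the points exposed so far whose conditional probability is at most $2^{-cn\ell}$.

\medskip
{\em Step 1. Large groups.}
Let $\ell\ge2d/\gamma$, with $\gamma$ from Corollary~\ref{cor: anti}(i). For some $y$, the sum of the $\ell$ new vectors lies in $v(y)$ plus the span of the earlier ones. Since $\gamma n\ell\le N/2$, this has probability at most $2Q\,2^{-\gamma n\ell}\le2^{-\gamma n\ell/2}$.

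\medskip
{\em Step 2. Small groups.}
Let $\ell<2d/\gamma$, and let $i$ be the largest index in $B_h$. We lower the degree by multiplying with a linear function, a device used for Reed--Muller codes in \cite{ASW}.

By $2$-independence, the point $y$ associated with $I_h$ differs from $x_i$, say in the coordinate $t$. Let $\lambda(x)$ be whichever of $x(t)$ and $1-x(t)$ satisfies $\lambda(x_i)=1$ and $\lambda(y)=0$. Put
$$
\Delta_t=\{S:\ t\notin S,\ S\cup\{t\}\in\Delta\},\qquad v_t(x)=(x^S)_{S\in\Delta_t}.
$$
Testing \eqref{eq: tangled} against the polynomials $\lambda(x)x^S$, $S\in\Delta_t$, gives
$\sum_{a\in I_h}\lambda(x_a)v_t(x_a)\equiv0\bmod2$.
Hence, for some $t$, the vector $v_t(x_i)$ lies in the $\F_2$-span of the vectors $v_t(x_a)$ of the other exposed points.

We have $|\Delta_t|\asymp n^{d-1}$, and each variable lies in $O(n^{d-2})$ members of $\Delta_t$. Choose $c_0$ so that $2r_0\le|\Delta_t|/2$. By Lemma~\ref{lem: subspace} and a union bound over $t$, the condition has probability at most $2^{-cn}$. This suffices because $\ell$ is bounded.
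\end{proof}

We keep $c_0$, $\kappa$ and $r_0$ fixed for the rest of the paper.

\begin{corollary}[No short relations]\label{cor: girth}
Let $m\le N$. The probability that $m$ random points are distinct and contain a $2$-dependent set of size at most $N/30$ is at most $2^{-cn}/Q$.
\end{corollary}

\begin{proof}
A $2$-circuit has at least three points. If it has $r+1$ points, then the first $r$ are tangled and determine the last one. We use this for $r\le2r_0$, and Corollary~\ref{cor: anti}(i) for longer circuits. The probability is at most
$$
\frac1Q\sum_{r=2}^{2r_0}N^{r+1}2^{-\kappa nr}
+\sum_{2r_0<\ell\le N/30}\binom N\ell\big(2^{-\gamma n\ell}+2^{-N/2}\big).
$$
The first term is at most $2^{-cn}/Q$. The second is at most $2^{-cN}$, since $nr_0\asymp N$ and $\sum_{\ell\le N/30}\binom N\ell\le2^{N/4}$.
\end{proof}

An $\R$-dependent set is $2$-dependent, as one sees by reducing a relation with coprime integer coefficients. So the corollary excludes short real relations as well.

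\section{Zeros of a random polynomial}\label{s: zeros}

Throughout this section and the next, $q=2^{20}$. We use a constant $A\ge2^{160}$ and an integer $r_1\le r_0$, both to be chosen in Section~\ref{s: proof}. Put $\mu_j=Q/2^j$, and let $J$ be the largest integer with $\mu_J\ge AN$. For $1\le j\le J$, set
$$
a_j=\min(\mu_j/N,\,n^8),\qquad m_j=a_jN,\qquad \delta_j=a_j^{-1/4},
$$
and let $k_j$ be the smallest even integer that is at least $8N/\log_2a_j$. The sequence $\delta_j$ is nondecreasing. Since $J\le dn$, we have
\begin{equation}\label{eq: parameters}
2^{8N}\le a_j^{k_j}\le2^{9N},\qquad k_j\le\frac N{17},\qquad
\delta_jm_j\ge N,\qquad \sum_{j\le J}\delta_j\le8A^{-1/4}.
\end{equation}

For an integer polynomial $f$, let
$$
Z_j=Z_j(f)=\{x\in\Omega:\ f(x)\equiv0\bmod2^j\}.
$$
Let $F_j$ be a flat of rank at most $r_1$ that contains as many points of $Z_j$ as possible, with ties broken by a fixed ordering of the flats. The quantity we wish to keep close to $1$ is
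$$
\rho_j=\frac{|G_j|}{\mu_j},\quad\text{where }G_j=Z_j\setminus F_j.
$$

Call a set of points {\em free} if every relation $\sum u_xv(x)\equiv0\bmod q$ on it has only even coefficients. An {\em obstruction} at level $j$ is any of the following:
\begin{enumerate}[(O1)]
\item a tangled sequence whose length lies in $[r_0,2r_0]$;
\item a $2$-circuit whose size lies in $(r_0,N/\sqrt n]$;
\item a minimal non-free set of size at most $k_j$ that carries a relation modulo $q$ with at least $N/\sqrt n$ odd coefficients.
\end{enumerate}
Let $\Gamma_j\subset\Omega$ be a random set that includes each point independently with probability $m_j/\mu_j$.

\begin{definition}[Spread and clean polynomials]
A polynomial $f$ is {\em $j$-spread} if every flat of rank at most $r_0$ contains at most $\delta_j\mu_j$ points of $G_j$. It is {\em $j$-clean} if $Z_j\cap\Gamma_j$ contains an obstruction at level $j$ with probability at most $1/Q$.
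\end{definition}

All these notions depend only on $f$ modulo $2^j$.

\begin{lemma}[Most polynomials are clean]\label{lem: clean}
There is $c_1\in(0,1)$, independent of $A$ and $r_1$, such that for $1\le j\le J$, a uniform polynomial modulo $2^j$ is $j$-clean with probability at least $1-2^{-c_1N}$.
\end{lemma}

\begin{proof}
We drop the index $j$ from the parameters. By Markov's inequality, it suffices to show that the expected number of obstructions in $Z_j\cap\Gamma_j$, over both $f$ and $\Gamma_j$, is at most $2^{-cN}$.

\medskip
{\em Step 1. Obstructions modulo $2$.}
By \eqref{eq: uniform values}, a $2$-independent sequence of length $r$ lies in $Z_j\cap\Gamma_j$ with probability $(m/Q)^r$. So, by Lemma~\ref{lem: tangled}, type (O1) contributes at most
$\sum_{r\ge r_0}(m2^{-\kappa n})^r\le2^{-cN}$.

A $2$-circuit of size $\ell$ has rank $\ell-1$, so it lies in $Z_j\cap\Gamma_j$ with probability at most $Q(m/Q)^\ell$. By Corollary~\ref{cor: anti}(i), type (O2) contributes at most
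$$
Q\sum_{r_0<\ell\le N/\sqrt n}m^\ell\big(2^{-\gamma n\ell}+2^{-N/2}\big)\le2^{-cN},
$$
where we used that $m\le n^8N$.

\medskip
{\em Step 2. Obstructions modulo $q$.}
By Fourier inversion, a set of $s$ points lies in $Z_j$ with probability $2^{-js}R$, where $R$ is the number of its relations modulo $2^j$. If the set is free then $R\le q^s$. This is trivial for $j\le20$. For $j>20$ every relation is divisible by $2^{j-20}$, since otherwise we could divide it by a power of $2$ and obtain a relation modulo $q$ with an odd coefficient.

A minimal non-free set of size $\ell$ becomes free when a point is removed. Hence it lies in $Z_j\cap\Gamma_j$ with probability at most $Q(qm/Q)^\ell$. By Corollary~\ref{cor: anti}(ii) and a union bound over the coefficients, $\Omega$ contains at most $(qQ)^\ell2^{-19N}/\ell!$ obstructions of type (O3) and size $\ell$. So this type contributes at most
$$
Q\,2^{-19N}\sum_{\ell\le k}\frac{(q^2m)^\ell}{\ell!}
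\le Q\,2^{-19N}\Big(\frac{eq^2m}{k}\Big)^k
\le Q\,2^{-19N}a^{2k}\le Q\,2^{-N}.
$$
Here we used $m/k\le a\log_2a$, the bound $a\ge2^{160}$, and \eqref{eq: parameters}.
\end{proof}

The next result is the central step of the paper.

\begin{proposition}[Halving]\label{prop: halving}
Let $20<j\le J$ and $i=j-20$, and let $f$ be uniform modulo $2^j$. With probability at least $1-2^{-2N}$, the following implication holds. If $f$ is $i$-clean, $i$-spread and $(j-1)$-spread, and if $\rho_i\le2$, then
$$
\rho_j\le\rho_{j-1}+5q\delta_j.
$$
\end{proposition}

\begin{proof}
Condition on $f$ modulo $2^i$, and assume that the three hypotheses concerning level $i$ hold. Then $f=f_0+2^ih$, where $f_0$ is fixed and $h$ is uniform modulo $q$. We write $a,m,\delta,k$ for the parameters of level $i$.

\medskip
{\em Step 1. Removing the relations.}
Let $U=G_i\cap\Gamma_i$, with $\Gamma_i$ independent of $h$. A binomial variable with mean at most $\lambda$ exceeds $6\lambda$ with probability at most $2^{-6\lambda}$. There are at most $Q^{r_0+1}\le2^N$ flats of rank at most $r_0$, and $\delta m\ge N$. Therefore, with probability at least $1-2/Q$, the set $U$ has at most $12m$ points, has at most $6\delta m$ points in each such flat, and contains no obstruction. If any of this fails, put $U'=\emptyset$.

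Otherwise let $Y$ be the union of all $2$-circuits of size at most $r_0$ in $U$, and put $U'=U\setminus Y$. We have $\rank Y<r_0$. If not, adding these circuits one at a time would produce a union with rank in $[r_0,2r_0]$, and its basis would be an obstruction (O1). Hence $|Y|\le6\delta m$, and so
\begin{equation}\label{eq: deleted}
\E_\Gamma|U\setminus U'|\le6\delta m+2\le7\delta m.
\end{equation}
As (O2) is absent, $U'$ has no $2$-circuit of size at most $N/\sqrt n$. So a relation modulo $q$ on $U'$ with one odd coefficient has at least $N/\sqrt n$ of them. As (O3) is absent, it follows that {\em every subset of $U'$ of size at most $k$ is free}.

\medskip
{\em Step 2. A moment bound.}
Consider the function $\chi=2\cdot\one_{Z_j}-\one_{Z_{j-1}}$, which is bounded by $1$ in absolute value and vanishes outside $Z_{j-1}$. For $x\in Z_i$, the number $g(x)=f_0(x)/2^i$ is an integer, and
$$
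\chi(x)=\frac2q\sum_{\substack{0<u<q\\ u\text{ odd}}}\ex\Big(\frac{u(g(x)+h(x))}q\Big).
$$
Hence $\E_h\chi(x_1)\cdots\chi(x_k)=0$ unless $\sum_su_sv(x_s)\equiv0\bmod q$ for some odd $u_1,\ldots,u_k$. If $x_1,\ldots,x_k\in U'$ and some point occurs exactly once among them, Step~1 rules out such a relation. Every other tuple uses at most $k/2$ different points. Thus
$$
\E_h\Big(\sum_{x\in U'}\chi(x)\Big)^k
\le\Big(\frac{12em}{k/2}\Big)^{k/2}\Big(\frac k2\Big)^k
\le(17km)^{k/2}\le(Nm)^{k/2}.
$$
By the inequalities of Jensen and Markov,
$$
\P_h\Big\{\E_\Gamma\Big|\sum_{x\in U'}\chi(x)\Big|>\delta m\Big\}
\le\Big(\frac N{\delta^2m}\Big)^{k/2}=a^{-k/4}\le2^{-2N}.
$$
Outside this event, \eqref{eq: deleted} gives
\begin{equation}\label{eq: balanced}
\sum_{x\notin F_i}\chi(x)=\sum_{x\in G_i}\chi(x)
=\frac{\mu_i}m\,\E_\Gamma\sum_{x\in U}\chi(x)\le8\delta_i\mu_i.
\end{equation}

\medskip
{\em Step 3. Changing the flat.}
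Replacing $F_i$ by $F_{j-1}$ changes the left side of \eqref{eq: balanced} by at most
$$
|G_{j-1}\cap F_i|+|G_i\cap F_{j-1}|\le\delta_{j-1}\mu_{j-1}+\delta_i\mu_i,
$$
because $f$ is spread at both levels. Using the optimality of $F_j$ and the identity $\mu_i=q\mu_j$, we conclude that
$$
2|G_j|\le2|Z_j\setminus F_{j-1}|=|G_{j-1}|+\sum_{x\notin F_{j-1}}\chi(x)
\le|G_{j-1}|+10q\delta_j\mu_j.
$$
Divide by $2\mu_j=\mu_{j-1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}\label{s: proof}

We now choose the remaining parameters. Let
$$
c_2=\min\big(c_0,\,c_1/(5d)\big),\qquad r_1=\lfloor c_2N/n\rfloor,
$$
so that $Q^{r_1+1}\le2^{c_1N/4}$. Choose $\eta\in(0,1)$ with $e^\eta\le2^{\min(c_1,\kappa c_2)/4}$. By \eqref{eq: parameters}, we can then take $A$ so large that
$$
\eta_j:=\frac\eta2+5q\sum_{i\le j}\delta_i\le\eta\quad\text{for all }j\le J.
$$

Call a tuple of $N-1$ points {\em generic} if any $2r_0+1$ of its entries are $2$-independent. The entries of a generic tuple that lie in a flat of rank $r\le2r_0$ are $2$-independent, and in particular there are at most $r$ of them.

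\begin{theorem}[A normal vector has few zeros]\label{thm: normal}
Let $x_1,\ldots,x_{N-1}$ be random points. The probability that they form a generic tuple, and that some primitive polynomial vanishing at all of them has $|G_J|>4AN$, is at most $2^{-cN}$.
\end{theorem}

\begin{proof}
Say that $f$ {\em passes level $j$} if $\rho_j\le1+\eta_j$ and $f$ is $j$-spread and $j$-clean. If $f$ passes level $J$, then $|G_J|\le2\mu_J\le4AN$. We shall bound the probability of each way in which a first failure can occur.

\medskip
{\em Step 1. Passing to a uniform polynomial.}
Let $w_j(f)$ be the number of generic tuples in $Z_j(f)$, divided by $\mu_j^{N-1}$. For any set $\mathcal B$ of polynomials modulo $2^j$, the union bound gives
\begin{equation}\label{eq: transfer}
\P\{\text{the tuple is generic and lies in $Z_j(f)$ for some $f\in\mathcal B$}\}
\le Q\,\E_f\big[w_j\one_{\mathcal B}\big],
\end{equation}
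where $f$ on the right is uniform. Indeed, $2^{jN}(\mu_j/Q)^{N-1}=2^j\le Q$.

A generic tuple has at most $r_1$ entries in $F_j$. Since $\mu_j\ge N$, the inequality $\rho_j\le1+\eta$ implies
\begin{equation}\label{eq: weight}
w_j\le e^{\eta N}\sum_{t\le r_1}\Big(\frac{NQ}{\mu_j}\Big)^t
\le e^{\eta N}Q^{r_1+1}\le2^{c_1N/2}.
\end{equation}

\medskip
{\em Step 2. Polynomials that are not clean.}
Let $\mathcal B$ consist of the $f$ that satisfy $\rho_j\le1+\eta$ but are not $j$-clean. By \eqref{eq: weight} and Lemma~\ref{lem: clean}, we have $\E_f[w_j\one_{\mathcal B}]\le2^{-c_1N/2}$.

\medskip
{\em Step 3. Polynomials that are not spread.}
Now let $\mathcal B$ consist of the $f$ that satisfy $\rho_j\le1+\eta$ but are not $j$-spread. Put $D=\delta_j\mu_j/(2r_0)$, and note that $D>1$ and $\mu_j/D\le n^2N$. For $f\in\mathcal B$, choose a flat $F$ that maximizes
$$
|Z_j\cap F|-D\rank F
$$
among the flats of rank at most $2r_0$. Let $r$ be its rank. For the flat spanned by $F_j$ together with a flat that violates spreadness, this expression exceeds $|Z_j\cap F_j|$. Thus $|Z_j\cap F|>|Z_j\cap F_j|$, which forces
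$$
r>r_1\quad\text{and}\quad|Z_j\setminus F|\le(1+\eta)\mu_j.
$$

By maximality, every smaller flat inside $F$ misses at least $D$ points of $Z_j\cap F$. This has two consequences. First, each $2$-independent sequence of length $t$ in $Z_j\cap F$ extends in at least $D^{r-t}$ ways to an ordered basis of $F$ contained in $Z_j$. Second, each such basis is tangled. Indeed, the flat spanned by all basis points but one misses at least two points of $F$, and the expansion of each of those involves the omitted basis point.

Let $\tau_r$ be the number of tangled sequences of length $r$ in $Z_j$. We have shown that $Z_j\cap F$ contains at most $\tau_rD^{t-r}$ sequences of length $t$ that are $2$-independent. Sorting the generic tuples by their entries in $F$, we obtain
$$
w_j\le e^{\eta N}\sum_{t\le r}N^t\tau_rD^{t-r}\mu_j^{-t}
\le e^{\eta N}(r+1)(n^2N)^r\,\frac{\tau_r}{\mu_j^r}.
$$
For each fixed $r\le2r_0$, Lemma~\ref{lem: tangled} and \eqref{eq: uniform values} give $\E_f\tau_r\le2^{-\kappa nr}\mu_j^r$. Therefore
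$$
\E_f[w_j\one_{\mathcal B}]\le e^{\eta N}\sum_{r_1<r\le2r_0}(r+1)(n^2N)^r2^{-\kappa nr}
\le2^{-\kappa c_2N/4}.
$$

\medskip
{\em Step 4. Too many zeros at a level $j>20$.}
Let $\mathcal B$ consist of the $f$ that pass all levels below $j$ but have $\rho_j>1+\eta_j$. By Proposition~\ref{prop: halving}, this set has probability at most $2^{-2N}$. On it, the inclusion $Z_j\subset Z_{j-1}$ and \eqref{eq: weight} give $w_j\le2^Nw_{j-1}\le2^{3N/2}$. Hence $\E_f[w_j\one_{\mathcal B}]\le2^{-N/2}$.

\medskip
{\em Step 5. Too many zeros at a level $j\le20$.}
We have
$$
\rho_j\le\frac{|Z_j|}{\mu_j}=1+\sum_{0<u<2^j}\E_x\ex\big(uf(x)/2^j\big).
$$
So if $\rho_j>1+\eta/2$, there are $1\le l\le20$ and an odd $u<2^l$ with $|\E_x\ex(uf(x)/2^l)|\ge\eta/(2q)$. By Lemma~\ref{lem: bias} with $\e=2^{-d}$, for each $l$ and $u$ this leaves at most $2^{\e N}$ possibilities for $f$ modulo $2^l$. A primitive polynomial is nonzero modulo $2$. By \eqref{eq: min distance}, the probability that a primitive polynomial of this kind vanishes at all the points is at most
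$$
20q\,2^{\e N}(1-\e)^{N-1}\le2^{-cN}.
$$

Every first failure is covered by one of Steps 2--5. Apply \eqref{eq: transfer} to the sets from Steps 2--4, and sum over the $J\le dn$ levels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
{\em Step 1. The case $m=N$.}
We claim that
\begin{equation}\label{eq: distinct}
\P\{x_1,\ldots,x_N\text{ are distinct and $\R$-dependent}\}\le\frac{CN}Q.
\end{equation}
For each proper subspace $L\subset\R^N$ spanned by integer vectors, fix a primitive polynomial $f_L$ orthogonal to $L$. Let $L_i$ be the real span of the vectors $v(x_s)$, $s\ne i$. Let $\mathcal E_i$ be the event that these $N-1$ points form a generic tuple and $x_i\in G_J(f_{L_i})$. Since $x_i$ is independent of the other points, Theorem~\ref{thm: normal} yields
$$
\P(\mathcal E_i)\le\frac{4AN}Q+2^{-cN}.
$$

Suppose that the points are distinct and $\R$-dependent. By Corollary~\ref{cor: girth}, we may assume that they contain no $2$-dependent set of size at most $N/30$. Then any $N-1$ of them form a generic tuple, and a real relation among them involves more than $N/30$ indices. For each of these indices, $L_i$ equals the span $L$ of all $N$ vectors. All the points lie in $Z_J(f_L)$, and at most $r_1$ of them lie in $F_J(f_L)$. So at least $N/60$ of the events $\mathcal E_i$ occur. By Markov's inequality this has probability at most $60\,\P(\mathcal E_1)$, which proves \eqref{eq: distinct}.

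\medskip
{\em Step 2. General $m$.}
Two of the $m$ points coincide with probability $(1+O(N^2/Q))\binom m2/Q$. If $m\le N/30$, the points are distinct and $\R$-dependent with probability at most $2^{-cn}/Q$, by Corollary~\ref{cor: girth}. If $m>N/30$, this probability is at most $2CN/Q$ by \eqref{eq: distinct}, because adding $N-m$ random points preserves distinctness with probability at least $1/2$. In both cases it is $O(1/N)\binom m2/Q$.
\end{proof}

\section{Applications}\label{s: applications}

In this section, spans, independence and circuits are taken over $\R$. Let $x_1,x_2,\ldots$ be random points. For $s=1,2,3$, let $Y_s$ be the number of points $y\notin\{x_1,\ldots,x_{N-s}\}$ such that $v(y)$ lies in the span of $v(x_1),\ldots,v(x_{N-s})$. We set $Y_s=0$ if these vectors are dependent. By \eqref{eq: distinct},
\begin{equation}\label{eq: Y1}
\E Y_1\le CN.
\end{equation}
For Theorem~\ref{thm: PTF} we need slightly more.

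\begin{proposition}[Tensors in a random hyperplane]\label{prop: hyperplane}
We have $Y_1/N\to0$ in probability.
\end{proposition}

The gain comes from the Szemer\'edi--Trotter theorem \cite{ST}. It states that $P$ points and $K$ lines in the real projective plane have at most $C_0(P^{2/3}K^{2/3}+P+K)$ incidences, where $C_0\ge1$ is an absolute constant. We use it in the following weighted form.

\begin{lemma}[Rich lines]\label{lem: ST}
Give finitely many points of the real projective plane weights in $[0,w]$, of total at most $Q$. Let $\lambda(\ell)$ be the weight on the line $\ell$. If $2C_0w\le t\le M$, then
$$
\sum_{\ell:\ t\le\lambda(\ell)\le M}\lambda(\ell)^2\le C\Big(\frac{Q^2w}t+QM\Big).
$$
\end{lemma}

\begin{proof}
For $s\ge t$, let $K$ be the number of lines of weight at least $s$. Keep each point with probability equal to its weight divided by $w$. The Szemer\'edi--Trotter theorem and Jensen's inequality give
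$$
sK/w\le C_0\big((Q/w)^{2/3}K^{2/3}+Q/w+K\big).
$$
Since $s/w\ge2C_0$, it follows that $K\le C(Q^2w/s^3+Q/s)$. Multiply by $4s^2$ and sum over $s=t,2t,4t,\ldots$ up to $M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: hyperplane}]
Fix $0<\e<1/(2C_0)$.

\medskip
{\em Step 1. Relations have few zero coefficients.}
The probability that $x_1,\ldots,x_N$ are distinct and satisfy a nontrivial relation with at least $\e N$ zero coefficients is $o(1/Q)$. To see this, take the coefficients to be coprime integers. By Corollary~\ref{cor: girth}, we may assume that at least $N/30$ of them are odd. Let $b=\lceil3/\e\rceil$. There are at most $2^N2^{b(1-\e)N}$ such coefficient vectors modulo $2^b$. By Corollary~\ref{cor: anti}(ii), each gives a relation with probability at most $2^{(1-b)N}$. The total is at most $2^{-N}$.

\medskip
{\em Step 2. Codimension two.}
With probability $\E Y_2/Q$, the first $N-2$ vectors are independent and $x_{N-1}$ is a new point whose vector lies in their span. Given this, $v(x_N)$ falls outside the span with probability at least $2^{-d}$, by \eqref{eq: min distance}. The $N$ points are then distinct and have exactly one relation up to scaling, and its last coefficient is zero. By symmetry among the indices, Step~1 and \eqref{eq: distinct}, the latter event has probability at most $\e CN/Q+o(1/Q)$. Since $\e$ can be arbitrarily small,
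$$
\E Y_2=o(N).
$$

\medskip
{\em Step 3. Projecting to a plane.}
By Theorem~\ref{thm: main}, the first $N-1$ vectors are independent with probability $1-o(1)$. Condition on the first $N-3$, assumed independent, and let $L$ be their span. Each $y\in\Omega$ with $v(y)\notin L$ has an image in the projective plane of $\R^N/L$. Put
$$
w=\e^2N,\qquad t=\e N,\qquad M=N/\e.
$$
Call such a point $y$ {\em heavy} if more than $w$ points have the same image as $y$, and {\em light} otherwise. Let $H$ be the number of heavy points. If $x_{N-2}$ is heavy then $Y_2>w-1$, so Step~2 gives $\E H=o(Q)$.

Hence, with probability $1-o(1)$, the points $x_{N-2}$ and $x_{N-1}$ are light, their images span a line, and $Y_3\le Y_2\le\e N$. We restrict to this event. Let $\lambda$ and $\lambda'$ count the light and the heavy points whose images lie on that line, so that
$$
Y_1=Y_3+\lambda+\lambda'-2.
$$
By \eqref{eq: Y1}, we have $\lambda>M$ with probability at most $C\e$. By Lemma~\ref{lem: ST}, applied to the images of the light points with their multiplicities, we have $t\le\lambda\le M$ with probability at most $C\e+o(1)$.

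It remains to bound $\lambda'$ when $\lambda\le M$. We count triples consisting of a heavy point and two light points on such a line. The heavy point and the first light point can be chosen in at most $HQ$ ways. They determine the line, which leaves at most $M$ choices for the second light point. Thus $\E[\lambda'\one_{\{\lambda\le M\}}]\le M\,\E H/Q=o(N)$.

Altogether, $\P\{Y_1>3\e N\}\le C\e+o(1)$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: PTF}]
Use the symmetric model with $n+1$ in place of $n$, so that $\Omega=\{0,1\}^n$ and $Q=2^n$. The upper bound follows from \eqref{eq: Cover}, because $N=o(Q)$.

The number $T(n,d)$ counts the regions into which the hyperplanes $v(x)^\perp$, $x\in\Omega$, divide $\R^N$. Given a linear order on $\Omega$, a {\em broken circuit} is a circuit with its least element removed. By the theorems of Whitney and Zaslavsky (see \cite{Stanley}), for every order the number of regions equals the number of subsets of $\Omega$ that contain no broken circuit.

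Choose a uniform subset $S$ of size $N-1$ and, independently, a uniform order. With probability $1-o(1)$, the set $S$ is independent and its span contains $o(N)$ further points $y$, by Theorem~\ref{thm: main} and Proposition~\ref{prop: hyperplane}. For each such $y$, the set $S\cup\{y\}$ contains a unique circuit. By Corollary~\ref{cor: girth}, the expected number of $y$ for which this circuit has at most $N/30$ elements is $O(2^{-cn})$, so we may assume that there are none.

Now $S$ contains a broken circuit only if some $y$ is the least element of its circuit. Over the random order, this has probability at most $o(N)\cdot30/N=o(1)$. Also, $S$ avoids the least point $x_*$ of $\Omega$ with probability $1-o(1)$. Hence, for some order, $(1-o(1))\binom Q{N-1}$ sets $S$ avoid $x_*$ and contain no broken circuit. Since $x_*$ belongs to no broken circuit, the sets $S\cup\{x_*\}$ contain none either. This gives $T(n,d)\ge(2-o(1))\binom Q{N-1}$.
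\end{proof}

\end{document}
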